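\documentclass[10pt]{article}
\usepackage{amsmath,amssymb,latexsym}

\newtheorem{lemma}{Lemma}
\newtheorem{prop}{Proposition}
\newtheorem{theorem}{Theorem}
\newtheorem{coro}{Corollary}

\newcommand{\A}{{\cal A}}
\newcommand{\B}{{\cal B}}
\newcommand{\Oh}{{\cal O}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\g}{{\mathfrak g}}
\newcommand{\chib}{\overline{\chi}}
\newcommand{\RW}{{\rm RW}}
\newcommand{\tr}{{\rm tr}}
\newcommand{\Tr}{{\rm Tr}}
\newcommand{\ev}{{\rm ev}}
\newcommand{\co}{{\rm co}}
\newcommand{\Ext}{{\rm Ext}}
\newcommand{\RHom}{R{\cal H}om}

\begin{document}
{\parindent0cm
\begin{center}
\bf\large
ON WEIGHT SYSTEMS COMING FROM HILBERT SCHEMES AND GENERALIZED KUMMER VARIETIES
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\bigskip

\begin{abstract}
We compute the Rozansky--Witten invariants of the Hilbert schemes of points on a
K3 surface and of the generalized Kummer varieties for all trivalent graphs.
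They are given by the two highest coefficients of the ${\rm gl}_N$ weight system,
and this proves a conjecture of Sawon. We also show that the weight systems for
knots coming from the known compact hyperk\"ahler manifolds span a proper subspace
of those coming from semisimple Lie algebras.
\end{abstract}

\section*{Introduction}

Rozansky and Witten attached to every compact hyperk\"ahler manifold a weight
system on trivalent graphs (\cite{RW}). Two infinite series of irreducible
manifolds are known, the Hilbert schemes $S^{[n]}$ of a K3 surface and the
generalized Kummer varieties~$K_n$ (\cite{Bea}). Sawon computed their invariants
for $n\leq 4$ and conjectured that the suitably normalized value of any connected
graph is linear in~$n$ (\cite{Saw}). Nieper-Wi{\ss}kirchen proved this for graphs
that are polynomials in closed polywheels, where the values can be reduced to
Chern numbers (\cite{NW}). To our knowledge, neither the conjecture nor the
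question whether polywheels generate all graphs has been settled since.
For lack of computations it has also been unclear whether these manifolds give
weight systems that Lie algebras do not give (see \cite{RoW}).

We will prove Sawon's conjecture by means of a closed formula, and answer the last
question for all known compact hyperk\"ahler manifolds. The model for part~b) of Theorem~\ref{knots}
is Lieberum's refinement (\cite{Lie}) of a theorem of Vogel (\cite{Vog}). There a
polynomial family of weight systems is studied through its highest coefficient, and
undetected diagrams are obtained by multiplying wheels with elements of Vogel's
algebra~$\Lambda$. Our closed formula also involves a polynomial family, that of ${\rm gl}_N$. We show that on a Hilbert
scheme the parameter $N$ is replaced by a class built from the Hochschild
cohomology of the surface, and that only the two highest coefficients survive this
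substitution. For this step we use the passage from Frobenius algebras to surfaces
(\cite{Kon}, \cite{BN1}) and a version for families of the Cardy condition of
open-closed field theory (\cite{CW}, \cite{Cos}).

\section{The Main Results}

All vector spaces are complex. As in \cite{BN1}, $\A$ is the space of chord diagrams
modulo the four-term relation, $\B$ is the space of Chinese characters modulo (AS)
and (IHX), and $\chib:\B\to\A$ is the symmetrization isomorphism. Univalent
vertices are called legs, and the degree is half the number of vertices. By a
trivalent graph we mean a diagram of the same kind without legs.

A metric Lie algebra $\g$ in a linear symmetric monoidal category assigns to a
diagram $D$ with $k$ legs a symmetric $k$-linear form $W_\g(D)$ on~$\g$. Let $X$ be
a compact complex manifold with a holomorphic symplectic form~$\sigma$. Then
$\g_X=T_X[-1]$ is a metric Lie algebra in the derived category of $X$, in which we
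admit morphisms of all even degrees. The bracket is the Atiyah class, the metric is
$\sigma:\g_X\otimes\g_X\to\Oh_X[-2]$, and every object $F$ is a $\g_X$-module by
means of its own Atiyah class (\cite{Kap}, \cite{RoW}). For $D$ of degree $k+d$ with
$k$ legs we obtain
\begin{equation}\label{rwclass}
\RW_X(D)=W_{\g_X}(D)\in H^{k+2d}(X,\Omega_X^k).
\end{equation}
The map $\RW_X$ takes disjoint unions to products. If $D$ is connected, then
\begin{equation}\label{product}
\RW_{X\times X'}(D)=\RW_X(D)+\RW_{X'}(D).
\end{equation}

Let $\Gamma$ be a connected trivalent graph with $2d$ vertices. Its value on
${\rm gl}_N$ with the trace form is a polynomial
$$
c_0(\Gamma)N^{d+2}+c_1(\Gamma)N^{d}+c_2(\Gamma)N^{d-2}+\ldots\ .
$$
The integer $c_h(\Gamma)$ is a signed count of the cellular embeddings of $\Gamma$
into the oriented surface of genus~$h$ (see Section~\ref{frob} and \cite{BN2}). The
manifolds $S^{[n]}$ and $K_n$ are indexed so that they have complex
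dimension~$2n$.

\begin{theorem}\label{main}
Let $X$ be a hyperk\"ahler manifold that is deformation equivalent to the Hilbert
scheme $S^{[n]}$ of a K3 surface or to $K_n$ $(n\geq 1)$. There is a class
$\eta\in H^2(X,\Oh_X)$ such that $\RW_X(\Gamma)=\beta_\Gamma\,\eta^d$ for every
connected trivalent graph $\Gamma$ with $2d>0$ vertices, where
\begin{align*}
\beta_\Gamma&=(-1)^{d+1}\big((n-1)(d+1)(d+2)\,c_0(\Gamma)-24\,c_1(\Gamma)\big)
&&\mbox{for $S^{[n]}$,}\\
\beta_\Gamma&=(-1)^{d+1}(n+1)(d+1)(d+2)\,c_0(\Gamma)
&&\mbox{for $K_n$.}
\end{align*}
\end{theorem}

The graph $\Theta$ has the value $2N^3-2N$, so $\beta_\Theta$ equals $12(n+3)$ and
$12(n+1)$ respectively. This determines $\eta$, and it is the normalization in which
Sawon's conjecture is stated. The conjecture says that $\beta_\Gamma$ is a
polynomial of degree $\leq 1$ in~$n$. It is therefore contained in
Theorem~\ref{main}.

If $\Gamma$ is any trivalent graph with $2n$ vertices, then the Rozansky--Witten
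invariant $b_\Gamma(X)$ is $\int_X\RW_X(\Gamma)\,\sigma^n$, multiplied by a constant
that depends only on~$n$. We take the constant of \cite{HS} and \cite{Saw}, for which
\begin{equation}\label{theta}
b_{\Theta^n}(S^{[n]})=12^n(n+3)^n,\qquad b_{\Theta^n}(K_n)=12^n(n+1)^{n+1}.
\end{equation}
These two values are computed in \cite{Saw}.

\begin{coro}\label{numbers}
Let $\Gamma$ have $2n$ vertices and connected components
$\Gamma_1,\ldots,\Gamma_r$. With the respective numbers of Theorem~\ref{main} we have
$$
b_\Gamma(S^{[n]})=\beta_{\Gamma_1}\cdots\beta_{\Gamma_r},\qquad
b_\Gamma(K_n)=(n+1)\,\beta_{\Gamma_1}\cdots\beta_{\Gamma_r}.
$$
If $\Gamma$ is $3$-connected, then $b_\Gamma(K_n)$ is $\pm 2(n+1)^3(n+2)$ when
$\Gamma$ is planar, and $0$ otherwise.
\end{coro}
{\bf Proof:}
By Theorem~\ref{main} we have $b_\Gamma=u\prod\beta_{\Gamma_i}$ with a factor $u$
that does not depend on~$\Gamma$. Formula~(\ref{theta}) gives $u=1$ and $u=n+1$. A
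non-planar graph has $c_0=0$. By Whitney's theorem a $3$-connected planar graph has
exactly two embeddings into the oriented sphere. They differ at all $2n$ vertices,
so they are counted with the same sign.
$\Box$

\smallskip

For example, the cube has the value $2N^6+22N^4-24N^2$. Its invariants are $348$ on
$S^{[4]}$ and $-1500$ on~$K_4$. The dodecahedron has the invariant $-31944$
on~$K_{10}$. Both graphs are oriented here by their planar embeddings.

We turn to knots. Coloring the circle of a chord diagram by an object $F$ defines a
map $\A\to H^*(X,\Oh_X)$. Its compositions with linear forms are the weight systems
coming from~$X$. We say that $X$ is {\em of known type} if it is a product of
hyperk\"ahler manifolds each of which is deformation equivalent to some $S^{[n]}$,
to some $K_n$, or to one of O'Grady's manifolds of dimension $6$ and~$10$
(\cite{OG}). This covers all simply connected compact hyperk\"ahler manifolds that
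we are aware of.

\begin{theorem}\label{knots}
a) In every degree, the weight systems coming from manifolds of known type are
linear combinations of weight systems coming from semisimple Lie algebras.

b) Let $d\geq 5$ and let $k\geq 2$ be even. The span of the connected Chinese
characters of degree $k+d$ with $k$ legs contains an element $Q_{k+d,k}$ that is
detected by ${\rm sl}_2$, but by no manifold of known type.
\end{theorem}

By part a) these manifolds do not detect Vogel's element, nor the elements
$D_{k+d,k}$ of \cite{Lie}. Hence Theorem~1 of \cite{Lie} remains true when they are
admitted along with the semisimple Lie algebras. By part b) they do not even give
all weight systems of the colored Jones polynomial in any degree $\geq 7$. Our
proof uses the construction of the two series from a surface. It does not decide
whether Theorem~\ref{knots} holds for a compact hyperk\"ahler manifold of a new
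deformation type.

\section{Weight Systems Coming from Frobenius Algebras}\label{frob}

Let $D$ be a connected diagram of degree $k+d$ with $k\geq 0$ legs and at least one
trivalent vertex. For a set $s$ of trivalent vertices, reverse the cyclic order at
the vertices in $s$ and thicken the diagram to an oriented surface. Let $h$ be its
genus, and let its $b$ boundary components carry $k_1,\ldots,k_b\geq 0$ of the legs.
The Euler characteristic of $D$ is $-d$, so
\begin{equation}\label{euler}
b=d+2-2h.
\end{equation}
Define
$$
G(D)=\sum_s(-1)^{|s|}\,p_{k_1}\cdots p_{k_b}\in\C[p_0,p_1,\ldots].
$$
Let $G_h(D)$ be the contribution of the surfaces of genus~$h$. By
Formula~(\ref{euler}) it is the homogeneous part of degree $d+2-2h$ of $G(D)$, where
every $p_i$ has degree~$1$. So $G_0$ and $G_1$ are the two highest parts. We extend
$G$ and $G_h$ linearly to combinations of such diagrams with fixed $k$ and~$d$.

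Let $A$ be a symmetric Frobenius algebra in a linear symmetric monoidal category.
This means that $A$ is an associative algebra with unit and with a linear form
$\tr$ such that $\tr(ab)$ is a symmetric perfect pairing. We will write identities
between morphisms as if objects had elements. The symmetry of the category is
inserted wherever two letters change places, and it accounts for all Koszul signs.
Let $\sum a_i\otimes a^i$ be the copairing of $A$, and put
$$
C(a)=\sum_i a_i\,a\,a^i,\qquad
H=\sum_{i,j}a_ia_ja^ia^j=\sum_jC(a_j)\,a^j .
$$
The commutator makes $A$ a metric Lie algebra. An expression of degree $k$ in a
single letter $x$ will stand for the corresponding symmetrized $k$-linear form.

\begin{lemma}\label{surfaces}
We have
$$
W_A(D)=\sum_s(-1)^{|s|}\,\tr\big(H^h\,C(x^{k_1})\cdots C(x^{k_{b-1}})\,x^{k_b}\big).
$$
Each trace depends only on $h$ and on the monomial $p_{k_1}\cdots p_{k_b}$.
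\end{lemma}
{\bf Proof:}
A trivalent vertex carries the form $\tr([a,b]c)=\tr(abc)-\tr(bac)$. Expanding all
vertices gives the signed sum of the values of $A$ on the ribbon graphs indexed
by~$s$. The value of a symmetric Frobenius algebra on a ribbon graph depends only on
the thickened surface with its marked legs (\cite{Kon}; see \cite{LP} for arbitrary
symmetric monoidal categories). The displayed trace is the value of a ribbon graph
with one vertex that has the required surface. Indeed, each factor $H$ adds a handle
to the disc, and a factor $C(x^j)$ adds a boundary component with $j$ legs.
$\Box$

\smallskip

For the algebra of $N\times N$ matrices we have $C(a)=\tr(a)\cdot 1$ and $H=1$. Thus
$W_{{\rm gl}_N}(D)$ is obtained from $G(D)$ by the substitution $p_0=N$,
$p_j=\tr(x^j)$. In particular, $G_h(\Gamma)=c_h(\Gamma)\,p_0^{d+2-2h}$ for a
trivalent graph. The center of ${\rm gl}_N$ does not contribute to a trivalent
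vertex, and $\tr(x),\ldots,\tr(x^k)$ are algebraically independent for $N\geq k$.
This gives the following well-known lemma.

\begin{lemma}\label{gl}
The polynomial $G(D)$ is determined by the values $W_{{\rm sl}_N}(D)$ for $N\geq 2$,
and it vanishes if all of them vanish.
\end{lemma}

\section{Weight Systems Coming from Hilbert Schemes}

In this section $S$ is a projective K3 surface or an abelian surface, with a fixed
non-zero holomorphic $2$-form. Let $M=S^{[m]}$, let $p:M\times S\to M$ be the
projection, and let $I$ be the ideal sheaf of the universal subscheme. Put
$$
A=Rp_*\RHom(I,I).
$$
Composition makes $A$ an associative algebra in the derived category of~$M$. The
trace $\RHom(I,I)\to\Oh_{M\times S}$, followed by integration over $S$ against the
$2$-form, defines $\tr:A\to\Oh_M[-2]$. By relative Serre duality $A$ is a symmetric
Frobenius algebra. The Riemann--Roch formula gives
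\begin{equation}\label{rank}
\tr(C(1))={\rm rank}\,A=\chi(\Oh_S)-2m.
\end{equation}
The next lemma combines the usual description of the tangent bundle and of Mukai's
form on $M$ (\cite{HL}, Chapter~10) with the module structure of \cite{Kap}.

\begin{lemma}\label{tangent}
There is a symplectic form on $M$ such that the metric Lie algebra $A$ is the
orthogonal direct sum of $\g_M$ and a central ideal. Consequently, $\RW_M(D)$ is the
restriction of $W_A(D)$ to $\g_M$ for every connected diagram $D$ with a trivalent
vertex.
\end{lemma}
{\bf Proof:}
Since $I$ has rank one, the trace splits the unit of $\RHom(I,I)$. We get an
orthogonal decomposition
$$
A=\big(R\Gamma(S,\Oh_S)\otimes\Oh_M\big)\oplus A_0
$$
whose first summand is central. For $z\in M$ the sheaf $I_z$ is simple. By Serre
duality the trace-free groups $\Ext^i(I_z,I_z)_0$ therefore vanish for $i\neq 1$. So
$A_0$ is a vector bundle placed in degree~$1$.

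The Lie algebra $\g_{M\times S}$ contains $p^*\g_M$ as a direct summand, and it acts
on~$I$. By adjunction this action gives a morphism of Lie algebras
$\kappa:\g_M\to A$. The trace of the Atiyah class of $I$ is the Atiyah class of
$\det I$. It vanishes because the universal subscheme has codimension two. Thus
$\kappa$ maps to~$A_0$. On the fiber over $z$ it is the Kodaira--Spencer isomorphism
$T_zM\to\Ext^1(I_z,I_z)_0$, so $\kappa$ identifies $\g_M$ with~$A_0$.

The metric of $A_0$ becomes a non-degenerate holomorphic $2$-form on $M$, which is
closed since $M$ is projective. The form $\tr([a,b]c)$ factors through the
projection to $A_0$ in each argument, and the last assertion follows.
$\Box$

\smallskip

Let $Z=\Ext^*_{S\times S}(\Oh_\Delta,\Oh_\Delta)$ be the Hochschild cohomology
of~$S$. As a vector space,
$$
Z^i\cong\bigoplus_{r+j=i}H^r(S,\Lambda^jT_S)\cong\bigoplus_{r+j=i}H^r(S,\Omega_S^j)
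$$
(see \cite{Swa}). So $Z$ lives in the degrees $0,\ldots,4$, and $Z^0=\C\cdot 1$.
Serre duality on $S\times S$ gives a trace $\Tr:Z^4\to\C$ that makes $Z$ a graded
symmetric Frobenius algebra. Let $\sum\zeta_l\otimes\zeta^l$ be its copairing and let
$e=\sum\zeta_l\zeta^l\in Z^4$. Independently of the scale of $\Tr$ we have
\begin{equation}\label{eulerclass}
e^2=0,\qquad \Tr(e)=\sum_i(-1)^i\dim Z^i=\chi_{\rm top}(S).
\end{equation}

The following proposition is the Cardy condition for the family~$I$. For single
objects it is known (\cite{CW}, \cite{Cos}). We need it as an identity in the derived
category of $M$, which is not implied by its restrictions to the points of~$M$. We
therefore give a proof.

\begin{prop}\label{cardy}
For a suitable scale of $\Tr$ there are morphisms $\iota:Z\otimes\Oh_M\to A$ and
$\tau:A\to Z\otimes\Oh_M[2]$ such that $\iota$ is a morphism of algebras with unit
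and
$$
C(a)=\iota(\tau(a)),\qquad \tr(\iota(\zeta)\,a)=\Tr(\zeta\,\tau(a)),\qquad
H=\iota(e).
$$
\end{prop}
{\bf Proof:}
Let $q:M\times S\times S\to M$ be the projection. For perfect complexes $F,F'$ on its
source write $[F,F']=Rq_*\RHom(F,F')$. The canonical bundle of $S\times S$ is
trivial. Relative Serre duality therefore gives traces $\Tr_F:[F,F]\to\Oh_M[-4]$
such that
\begin{equation}\label{serre}
\Tr_F(f'\circ f)=\Tr_{F'}(f\circ f')
\end{equation}
is a perfect pairing between $[F',F]$ and $[F,F']$.

Let $I_1$ and $I_2$ be the two pullbacks of $I$. We apply this to
$L=\RHom(I_2,I_1)$ and $J=\Oh_{M\times\Delta}$. Base change and the K\"unneth formula
give isomorphisms of algebras
$$
[J,J]=Z\otimes\Oh_M,\qquad [L,L]=A\otimes A^{\rm op}.
$$
Here $b\otimes c$ acts on $L$ by $y\mapsto byc$. We choose the volume form on
$S\times S$ so that $\Tr_L=\tr\otimes\tr$, and we put $\Tr=\Tr_J$.

The derived restriction of $L$ to $M\times\Delta$ is $\RHom(I,I)$, which is self-dual
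under the trace pairing. By adjunction we may identify $[L,J]$ with $A$, where $a$
corresponds to the map that sends $y$ to the trace of~$ay$. The right action of
$[L,L]$ is then
\begin{equation}\label{right}
a\circ(b\otimes c)=cab.
\end{equation}
Let $\ev:L\to J$ correspond to the unit of $A$, and define
$\iota(\zeta)=\zeta\circ\ev$. By Formula~(\ref{right}) we have
$a=\ev\circ(a\otimes 1)$, and hence
\begin{equation}\label{left}
\zeta\circ a=\iota(\zeta)\circ(a\otimes 1)=\iota(\zeta)\,a.
\end{equation}
Taking $a=\iota(\zeta')$ shows that $\iota$ is multiplicative. It clearly preserves
the unit.

Since the pairing~(\ref{serre}) is perfect, there is a unique morphism
$\co:J\to L[2]$ with $\Tr(a\circ\co)=\tr(a)$ on $[L,J]=A$. Define
$\tau(a)=a\circ\co$. Formula~(\ref{left}) gives
$$
\Tr(\zeta\,\tau(a))=\Tr\big((\iota(\zeta)a)\circ\co\big)=\tr(\iota(\zeta)a),
$$
which is the second identity. Next, Formulas~(\ref{serre}) and~(\ref{right}) give
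$$
(\tr\otimes\tr)\big(\co\circ\ev\circ(b\otimes c)\big)
=\Tr\big(\ev\circ(b\otimes c)\circ\co\big)=\tr(cb).
$$
This equation characterizes the copairing, so $\co\circ\ev=\sum a^i\otimes a_i$. We
obtain the first identity:
$$
\iota(\tau(a))=a\circ\co\circ\ev=\sum_i a_i\,a\,a^i=C(a).
$$
Finally, we have
$$
\sum_j\tau(a_j)\otimes a^j=\sum_l\zeta_l\otimes\iota(\zeta^l),
$$
because pairing the first factor with $\zeta$ gives $\iota(\zeta)$ on both sides.
Applying $\iota$ to the first factor and multiplying yields
$H=\sum C(a_j)a^j=\iota(e)$.
$\Box$

\smallskip

Lemma~\ref{surfaces} and Proposition~\ref{cardy} combine to
\begin{equation}\label{master}
W_A(D)=\sum_s(-1)^{|s|}\,\Tr\big(e^h\,\tau(x^{k_1})\cdots\tau(x^{k_b})\big).
\end{equation}
In comparison with ${\rm gl}_N$, the number $N$ has become the class $\tau(1)$, and
every handle has acquired the factor~$e$.

\section{The Two Highest Coefficients}

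If $S$ is a K3 surface, put $m=n$ and $X_0=M$. If $S$ is abelian, put $m=n+1$ and let
$X_0=K_n$ be the fiber of the summation map $M\to S$ over~$0$. In the second case
translation defines an \'etale covering $K_n\times S\to M$ (\cite{Bea}). Since $K_n$
has no holomorphic $1$-forms, the symplectic form of $M$ pulls back to a sum of
symplectic forms on the two factors. The classes~(\ref{rwclass}) commute with \'etale
pullback, and the Atiyah class of $T_S$ is zero. By Formula~(\ref{product}) we
therefore have in both cases
\begin{equation}\label{restrict}
\RW_{X_0}(D)=\RW_M(D)|_{X_0}
\end{equation}
for every connected diagram $D$ with a trivalent vertex. In both cases
$H^1(X_0,\Oh_{X_0})=0$.

To pass from $X_0$ to its deformations we use the independence of the complex
structure that was observed for the numerical invariants in \cite{RW} and \cite{HS}.

\begin{lemma}\label{deform}
Let $X$ and $X'$ be deformation equivalent irreducible compact hyperk\"ahler
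manifolds. Let $D$ be a linear combination of diagrams, not necessarily connected,
with a fixed degree and a fixed number of legs. If $\RW_X(D)=0$, then
$\RW_{X'}(D)=0$.
\end{lemma}
{\bf Proof:}
The symplectic forms are unique up to scalars, which do not affect the statement. By
a theorem of Verbitsky (\cite{Ver}), $X$ and $X'$ are joined by a finite chain of
twistor families. So we may assume that they are two complex structures induced by
the same hyperk\"ahler metric.

The Atiyah class is represented by the curvature tensor. Hence $\RW_X(D)$ is
represented by a $\overline\partial$-closed form $\alpha$ that is given at each point
by a universal algebraic expression in the curvature, the complex structure
and~$\sigma$. The unit quaternions act on the tangent bundle by parallel isometries
that fix the curvature tensor. One of them, say $u$, carries the complex structure
and the symplectic form of $X$ to those of~$X'$. Thus $u\alpha$ represents
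$\RW_{X'}(D)$. The action of $u$ on forms commutes with the Laplacian (see
\cite{Ver}). So the harmonic part of $u\alpha$ vanishes if that of $\alpha$ does.
$\Box$

\begin{prop}\label{vanish}
Let $X$ be as in Theorem~\ref{main}. Let $D$ be a linear combination of connected
diagrams with trivalent vertices, of fixed degree and with a fixed number of legs. If
$G_0(D)=G_1(D)=0$, then $\RW_X(D)=0$.
\end{prop}
{\bf Proof:}
In Formula~(\ref{master}) the terms with $h\geq 2$ vanish because $e^2=0$. The terms
with $h\leq 1$ cancel by the assumption and the last sentence of
Lemma~\ref{surfaces}. Now apply Lemma~\ref{tangent}, Formula~(\ref{restrict}) and
Lemma~\ref{deform}.
$\Box$

\medskip

{\bf Proof of Theorem~\ref{main}:}
The class $\tau(1)$ lies in $\bigoplus_i H^{2-i}(M,\Oh_M)\otimes Z^i$. Since
$H^1(X_0,\Oh_{X_0})=0$, its restriction to $X_0$ has the form
$$
\nu=\varepsilon\cdot 1+v\qquad
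\mbox{with $\varepsilon\in H^2(X_0,\Oh_{X_0})$ and $v\in Z^2$.}
$$
The form $\Tr$ vanishes outside $Z^4$, and $ev=0$. With Formula~(\ref{eulerclass})
this gives
$$
\Tr(\nu^b)=\binom b2\Tr(v^2)\,\varepsilon^{b-2},\qquad
\Tr(e\,\nu^b)=\chi_{\rm top}(S)\,\varepsilon^b .
$$
For $b=2$, Proposition~\ref{cardy} and Formula~(\ref{rank}) show that
$$
\Tr(v^2)=\Tr(\nu^2)=\tr(C(1))=\chi(\Oh_S)-2m.
$$
By Lemma~\ref{tangent} and Formulas~(\ref{euler}), (\ref{master})
and~(\ref{restrict}) we get
\begin{align*}
\RW_{X_0}(\Gamma)&=c_0(\Gamma)\,\Tr(\nu^{d+2})+c_1(\Gamma)\,\Tr(e\,\nu^d)\\
&=\left(\binom{d+2}2\big(\chi(\Oh_S)-2m\big)\,c_0(\Gamma)
+\chi_{\rm top}(S)\,c_1(\Gamma)\right)\varepsilon^d.
\end{align*}
The triple $(\chi(\Oh_S),\chi_{\rm top}(S),m)$ is $(2,24,n)$ in the first case and
$(0,0,n+1)$ in the second. This proves the theorem for $X_0$ with
$\eta=-\varepsilon$.

For a deformation $X$ of $X_0$ with any symplectic form, put
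$\eta=\RW_X(\Theta)/\beta_\Theta$. Lemma~\ref{deform}, applied to
$\beta_\Theta^d\,\Gamma-\beta_\Gamma\,\Theta^d$, gives
$\RW_X(\Gamma)=\beta_\Gamma\,\eta^d$.
$\Box$

\section{The Elements $Q_{k+d,k}$}

Vogel's graded algebra $\Lambda$ acts on connected diagrams by insertion at a
trivalent vertex. The action does not change the number of legs. By \cite{Vog} there
are algebra morphisms $\chi_N:\Lambda\to\C$ with
\begin{equation}\label{character}
W_{{\rm sl}_N}(\lambda\cdot D)=\chi_N(\lambda)\,W_{{\rm sl}_N}(D).
\end{equation}
On Vogel's elements $t$, $x_3$ and $x_5$, which have degrees $1$, $3$ and $5$, their
values for the trace form are
$$
\chi_N(t)=N,\qquad \chi_N(x_3)=N^3+12N,\qquad \chi_N(x_5)=N^5+32N^3+48N.
$$
In \cite{Lie} a wheel is multiplied by an element on which the characters of all
simple Lie algebras vanish. In view of Proposition~\ref{vanish}, it suffices here to
remove the two highest coefficients of~$\chi_N$. For $d\geq 5$ put
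\begin{equation}\label{lambda}
\lambda_d=t^{d-5}\,(3x_5-8t^2x_3+5t^5),\qquad\mbox{so that}\quad
\chi_N(\lambda_d)=144\,N^{d-4}.
\end{equation}
Let $w_k$ be the wheel with $k$ legs, and define $Q_{k+d,k}=\lambda_d\cdot w_k$.

\begin{prop}\label{elements}
For $d\geq 5$ and even $k\geq 2$ we have $G_0(Q_{k+d,k})=G_1(Q_{k+d,k})=0$ and
$W_{{\rm sl}_2}(Q_{k+d,k})\neq 0$.
\end{prop}
{\bf Proof:}
Lemma~\ref{gl} and Formulas~(\ref{character}) and~(\ref{lambda}) give
$G(Q_{k+d,k})=144\,p_0^{d-4}\,G(w_k)$. Every thickening of a wheel is an annulus, so
this polynomial is homogeneous of degree $d-2$. By Formula~(\ref{euler}) it equals
$G_2(Q_{k+d,k})$. The polynomial $W_{{\rm sl}_2}(w_k)$ is the trace of
$({\rm ad}\,x)^k$, which is not zero for even~$k$. Since $\chi_2(\lambda_d)\neq 0$,
the second assertion follows.
$\Box$

\medskip

{\bf Proof of Theorem~\ref{knots}:}
Let $X$ be of known type. For $D\in\B$, the value of $\chib(D)$ for an object $F$ is
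obtained by letting the legs of $\RW_X(D)$ act on $F$ and taking the trace. So all
weight systems coming from $X$ vanish on $\chib(D)$ if $\RW_X(D)=0$. For a semisimple
metric Lie algebra $\g$, all weight systems coming from $\g$ vanish on $\chib(D)$ if
and only if $W_\g(D)=0$. This follows from the Poincar\'e--Birkhoff--Witt theorem,
since finite-dimensional irreducible representations separate the center of~$U(\g)$.

\smallskip

We first prove b). By Propositions~\ref{vanish} and~\ref{elements}, the class of
$Q_{k+d,k}$ vanishes on the factors of $X$ that belong to one of the two series. On
O'Grady's manifolds it vanishes because it has cohomological degree $k+2d\geq 12$.
Formula~(\ref{product}) gives $\RW_X(Q_{k+d,k})=0$, whereas ${\rm sl}_2$ detects
$Q_{k+d,k}$ by Proposition~\ref{elements}.

\smallskip

For a), let ${\cal N}\subset\B$ be the intersection of the kernels of $W_\g$ for all
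semisimple metric Lie algebras~$\g$. As $\B$ has finite dimension in each degree, it
is enough to show that $\RW_X({\cal N})=0$.

Under disjoint union, $\B$ is the symmetric algebra on the span $P$ of the connected
Chinese characters, with the coproduct for which $P$ is primitive. The space
${\cal N}$ is an ideal. It is homogeneous for the number of legs, and by rescaling
the metrics also for the degree. The map $W_{\g\oplus\g'}$ is the coproduct followed
by $W_\g\otimes W_{\g'}$, so ${\cal N}$ is a Hopf ideal. The surjection
$S(P/P\cap{\cal N})\to\B/{\cal N}$ of connected graded Hopf algebras is injective on
primitive elements, hence injective. Thus $P\cap{\cal N}$ generates~${\cal N}$.

Since $\RW_X$ is multiplicative, it remains to consider a non-zero element
$D\in P\cap{\cal N}$ of degree $k+d$ with $k$ legs. Kneissler showed that the Lie
algebras ${\rm sl}_N$ and ${\rm so}_N$ detect all of $P$ up to degree~$12$
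(\cite{Kne}). So $k+d\geq 13$. A connected diagram has $d\geq -1$, hence
$k+2d\geq 12$, and the class of $D$ vanishes on O'Grady's manifolds. By
Lemma~\ref{gl} we have $G(D)=0$, so by Proposition~\ref{vanish} it also vanishes on
the other factors of~$X$. Formula~(\ref{product}) now gives $\RW_X(D)=0$.
$\Box$
}

\end{document}
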